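\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Absence of collapse]{Absence of collapse for the hyperbolic cubic
Schr\"odinger equation: large data in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
\[
i\partial_t u + \partial_1^2 u - \partial_2^2 u = |u|^2 u
\]
on $\R^2$, with $H^1$ initial data of any size and without symmetry.
We prove that a solution can blow up only by sending a definite amount of mass
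to spatial infinity in finite time. In particular, a solution whose mass stays
in the plane cannot collapse. For data of finite variance, we prove that the
solution scatters unless a definite amount of mass escapes faster than every
linear rate. Neither kind of escape can occur when the mass is less than $4\pi$,
a value above the ground state mass of the focusing elliptic equation.
The proofs treat the equation, in a null direction, as a one-dimensional kinetic
equation whose collision term is dominated by the dissipation in a
Planchon--Vega identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the hyperbolic, or nonelliptic, Schr\"odinger
initial value problem
\begin{equation}
\begin{cases}
i\partial_t u + \partial_1^2 u - \partial_2^2 u = |u|^2 u, \\
u(0,z) = u_0(z),
\end{cases}
\qquad z = (z_1,z_2) \in \R^2.
\label{HNLS}
\end{equation}
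The sign of the nonlinearity is immaterial, since it is reversed by conjugating
$u$ and exchanging $z_1$ with $z_2$. Solutions conserve the mass and the
Hamiltonian,
\[
M := \int_{\R^2} |u|^2 \, dz,
\qquad
H := \int_{\R^2} |\partial_1 u|^2 - |\partial_2 u|^2 + \tfrac12 |u|^4 \, dz.
\]
The scaling $u \mapsto \lambda u(\lambda^2 t, \lambda z)$ preserves both
\eqref{HNLS} and $M$, so the problem is mass-critical. The Hamiltonian is
indefinite and controls no Sobolev norm.

Equation \eqref{HNLS} describes the envelope of a packet of gravity waves on
deep water \cite{Za, To}, as well as optical pulses in normally dispersive
planar waveguides \cite{SS}. Its Strichartz estimates are those of the elliptic
equation, which gives local well-posedness and scattering for small mass
\cite{GS93}.

For large data the two equations appear to behave very differently. The focusing
elliptic equation $i\partial_t u + \Delta u = -|u|^2u$ is globally well-posed
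below the mass $M(Q) \approx 11.70$ of its ground state \cite{We, Do}. Above that
mass it has an open set of solutions that \emph{collapse}: part of the mass
concentrates at a point in finite time \cite{MR}. For \eqref{HNLS}, formal
arguments and numerical experiments have long suggested that there is no
collapse; see \cite{SS} and the survey \cite{SW}. Virial identities restrict
the contraction of the solution as a whole, but they do not prevent a part of
the mass from concentrating.

We recall what is known for large data. Ghidaglia and Saut \cite{GS96} showed
that there are no localized traveling waves. Kevrekidis, Nahmod, and Zeng
\cite{KNZ} constructed standing and self-similar waves of infinite mass.
Rogers and Vargas \cite{RV} proved that a solution blowing up in finite time
concentrates mass on rectangles of small area, whose eccentricity is not
controlled. Dodson, Marzuola, Pausader, and Spirn \cite{DMPS} obtained a profile
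decomposition and deduced that, if scattering fails, then it fails for a
solution of minimal mass. These results leave open whether collapse can occur.

Our purpose is to show that a solution of \eqref{HNLS} stays regular for as long
as no mass is lost to spatial infinity. The main tool is a bilinear virial
identity of the kind found by Planchon and Vega \cite{PV} and by Colliander,
Grillakis, and Tzirakis \cite{CGT}. We use it in a null direction of
$\partial_1^2 - \partial_2^2$. There the nonlinearity drops out, and the identity
becomes the one used by Bony \cite{Bo} for one-dimensional Boltzmann models.

\subsection{Preliminaries}

We write $A \lesssim B$ if $A \le CB$ for an absolute constant $C$. Set
\[
H^\infty := \bigcap_{k} H^k(\R^2),
\qquad
\Sigma := \{ u \in H^1(\R^2) : |z| u \in L^2(\R^2) \}.
\]
By time reversal it suffices to consider $t \ge 0$. We say that $u$
\emph{scatters} if it exists for all $t \ge 0$ and
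$e^{-it(\partial_1^2 - \partial_2^2)} u(t)$ converges in $L^2$ as $t \to \infty$.

We use the following standard consequences of the Strichartz estimates;
see \cite{GS93, SW}.

\begin{thm}[Local theory]\label{T:local}
For each $u_0 \in L^2$ there is a unique maximal solution
$u \in C([0,T); L^2) \cap L^4_{\mathrm{loc}}([0,T); L^4)$ of \eqref{HNLS}.
If $u \in L^4([0,T) \times \R^2)$, then $T = \infty$ and $u$ scatters.
Membership in $H^1$, $H^\infty$, or $\Sigma$ persists on $[0,T)$.
On compact subintervals of $[0,T)$, the solution map is continuous from $L^2$
to $C_t L^2 \cap L^4$ and from $H^1$ to $C_t H^1$.
If $u_0 \in H^1$ and $T < \infty$, then $\|\nabla u(t)\|_{L^2} \to \infty$ as
$t \to T$.
\end{thm}

\subsection{Global theory}

The main result is the following.

\begin{thm}[Absence of collapse]\label{T:main}
Let $u_0 \in H^1(\R^2)$ have mass $M$, and let $u$ be the maximal solution of
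\eqref{HNLS} on $[0,T)$. Suppose that either
\begin{enumerate}
\item[(a)] $T < \infty$, or
\item[(b)] $T = \infty$, $u_0 \in \Sigma$, and $u$ does not scatter.
\end{enumerate}
Then $M \ge 4\pi$, and there is a function $R(t)$ with
$R(t)/(1+t) \to \infty$ as $t \to T$ such that
\begin{equation}
\inf_{z_0 \in \R^2} \int_{|z - z_0| \ge R(t)} |u(t,z)|^2 \, dz \ge c M^{-5}
\label{escape}
\end{equation}
for all $t$ sufficiently close to $T$. Here $c > 0$ is an absolute constant.
In case \textup{(a)} we also have
\begin{equation}
\int_0^T \|u(t)\|_{\dot H^{1/2}}^2 \, dt = \infty.
\label{rate}
\end{equation}
\end{thm}

Thus $u$ continues past a finite time $T$ whenever the measures $|u(t)|^2 dz$,
$t < T$, are tight, even if only up to translations. This is so, for instance,
if $\| |z|^\theta u(t)\|_{L^2}$ stays bounded for some $\theta > 0$.
For the elliptic equation, by contrast, the variance remains bounded for every
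blowup solution with data in $\Sigma$.

Scaling alone shows that $\int_0^T \|\nabla u\|_{L^2}^2 \, dt$ diverges at a
blowup time. By \eqref{rate} and interpolation, even
$\int_0^T \|\nabla u\|_{L^2} \, dt$ diverges. This excludes the self-similar
rate, the log-log rate, and every rate $(T-t)^{-\beta}$ with $\beta < 1$.

The same estimates give explicit mass thresholds, and a scattering criterion
valid at any mass.

\begin{thm}[Global regularity and scattering]\label{T:global}
Let $u$ be a maximal solution of \eqref{HNLS} with mass $M$.
\begin{enumerate}
\item[(i)] If $u_0 \in H^1$ and $M < 4\pi$, then $u$ is global and bounded in
$H^1$. If moreover $u_0 \in \Sigma$, then $u$ scatters.
\item[(ii)] If $u_0 \in \Sigma$ and $u$ is bounded in $H^{1/2}$ on its interval
of existence, then $u$ is global, is bounded in $H^1$, and scatters.
\item[(iii)] If $u_0 \in L^2$ and $M < 2\pi$, then $u$ scatters and
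$\|u\|_{L^4_{t,z}}^4 \le 2M^2/(2\pi - M)$.
\end{enumerate}
\end{thm}

Note that $4\pi \approx 12.57 > M(Q)$. We do not claim that either threshold is
sharp. Nor do we prove global existence for all data: we do not know whether
the escape \eqref{escape} ever takes place. Theorem \ref{T:main} shows that it
is the only possible obstruction. In this respect it resembles von Zeipel's
theorem \cite{Ze} on noncollision singularities in the $n$-body problem.

The proof of Theorem \ref{T:main} has three steps.

\textbf{A kinetic equation.}
In null coordinates $(x,y)$, the squared modulus of the Fourier transform of $u$
in $y$ is transported in $x$, with velocity equal to the frequency $\eta$. The
nonlinearity acts as a collision term that is local in $x$ and conserves mass
and momentum. The rate $I(t)$ at which pairs of mass elements move apart is
therefore nondecreasing. In \S\ref{S:kinetic} we show that its increase also
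bounds the growth of $\| |\partial_y|^{1/2} u \|_{L^2}^2$.

\textbf{Control of a full derivative.}
Bilinear estimates, proved in \S\ref{S:bilinear}, bound $\|\partial_y u\|_{L^2}$
linearly in terms of $\| |\partial_y|^{1/2} u \|_{L^2}^2$, for any mass and
uniformly in time. Consequently $\|\partial_y u\|_{L^2}$ can be large only when
$I$ is comparably large and \emph{positive}.

\textbf{Expansion.}
A solution with large velocities must therefore expand at a rate comparable to
those velocities. In \S\ref{S:main} we show that such a motion cannot have
finite total length.

\section{The kinetic equation and basic estimates}\label{S:kinetic}

\subsection{Null coordinates}

Set $x = (z_1 + z_2)/2$ and $y = (z_1 - z_2)/2$. Then \eqref{HNLS} becomes
\begin{equation}
i \partial_t u + \partial_x \partial_y u = |u|^2 u,
\label{null}
\end{equation}
which is symmetric in $x$ and $y$. Since $dz = 2\,dx\,dy$, the mass in these
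coordinates is
\[
\mu := \iint |u|^2 \, dx\, dy = M/2.
\]
We assume throughout that $\mu > 0$. Define
\[
\hat u(t,x,\eta) := \frac{1}{\sqrt{2\pi}} \int e^{-iy\eta} u(t,x,y) \, dy,
\qquad f := |\hat u|^2.
\]
Equation \eqref{null} reads
$(\partial_t + \eta\partial_x)\hat u = -i\,\widehat{|u|^2u}$, and so
\begin{equation}
\partial_t f + \eta\, \partial_x f = \cC,
\qquad
\cC := 2 \Im \big( \overline{\hat u} \; \widehat{|u|^2 u} \big).
\label{kinetic}
\end{equation}
We shall use the densities
\[
m := \int f \, d\eta, \qquad j := \int \eta f \, d\eta, \qquad
e := \int \eta^2 f \, d\eta,
\]
the moments
\[
P(t) := \iint |\eta| f \, d\eta\, dx, \qquad
E(t) := \iint \eta^2 f \, d\eta\, dx = \iint |\partial_y u|^2 \,dx\,dy,
\]
and the interaction densities
\[
d_p(t,x) := \iint |\eta - \eta'|^p f(t,x,\eta) f(t,x,\eta') \, d\eta\, d\eta'.
\]
Note that $d_2 = 2(me - j^2)$.

Computations involving $\cC$ are made for $H^\infty$ solutions on compact time
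intervals. For such solutions all the integrals below converge absolutely, and
the moments of $f$ in $\eta$ belong to $W^{1,1}_x$.

\subsection{The collision term}

Fix $(t,x)$. For $b \in \R$ put
\[
G_b(\eta) := \hat u(\eta)\, \overline{\hat u(\eta + b)},
\qquad
\Delta_b \phi(\eta) := \phi(\eta + b) - \phi(\eta),
\]
so that
\begin{equation}
d_p = \int |b|^p \, \|G_b\|_{L^2_\eta}^2 \, db.
\label{dp}
\end{equation}

\begin{lem}\label{L:collision}
For every real measurable $\phi$ of polynomial growth,
\begin{equation}
\int \phi\, \cC \, d\eta
= -\frac{1}{2\pi} \iiint_{|a| \le |b|} \Delta_a \Delta_b \phi(\eta) \,
\Im \big( G_b(\eta) \overline{G_b(\eta + a)} \big) \, d\eta\, da\, db.
\label{collision}
\end{equation}
\end{lem}

\begin{proof}
Write $\hat u_k = \hat u(\eta_k)$ and $\phi_k = \phi(\eta_k)$, where
$\eta_4 = \eta_1 - \eta_2 + \eta_3$. Then
\[
\int \phi\, \cC \, d\eta
= \frac1\pi \iiint \phi_4 \,
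\Im\big( \hat u_1 \overline{\hat u_2}\, \hat u_3 \overline{\hat u_4} \big)
\, d\eta_1\, d\eta_2\, d\eta_3.
\]
The imaginary part is unchanged by the exchanges $1 \leftrightarrow 3$ and
$2 \leftrightarrow 4$, and it changes sign under $(1,3) \leftrightarrow (2,4)$.
We may thus replace $\phi_4$ by $-\frac14(\phi_1 - \phi_2 + \phi_3 - \phi_4)$.
Now substitute
\[
(\eta_1,\eta_2,\eta_3,\eta_4) = (\eta,\ \eta + a,\ \eta + a + b,\ \eta + b).
\]
The resulting integrand is symmetric in $a$ and $b$, so its integral is twice
the integral over $|a| \le |b|$.
\end{proof}

\begin{cor}\label{C:collision}
We have $\int \cC \, d\eta = \int \eta\, \cC \, d\eta = 0$. Moreover, for
Lipschitz $\phi$ and $\eta_0 \in \R$,
\begin{align}
\Big| \int \phi\, \cC \, d\eta \Big| &\le \frac1\pi \|\phi'\|_{L^\infty} \, d_2,
\label{Lip} \\
\Big| \int |\eta|\, \cC \, d\eta \Big| &\le \frac{1}{2\pi} \, d_2,
\label{abs} \\
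\Big| \int \sgn(\eta - \eta_0)\, \cC \, d\eta \Big| &\le \frac1\pi \, d_1.
\label{sgn}
\end{align}
\end{cor}

\begin{proof}
Second differences of affine functions vanish, which gives the first claim.
For \eqref{Lip}, use the bound
$|\Delta_a \Delta_b \phi| \le 2|a| \|\phi'\|_{L^\infty}$, Cauchy--Schwarz in
$\eta$, and the identity $\int_{|a| \le |b|} |a| \, da = b^2$.

For the other two estimates we keep the imaginary part. Any $G \in L^2(\R)$
satisfies
\[
\iint \big( \Im ( G(\eta) \overline{G(\eta')} ) \big)^2 d\eta\, d\eta'
= \frac12 \|G\|_{L^2}^4 - \frac12 \Big| \int G^2 \, d\eta \Big|^2
\le \frac12 \|G\|_{L^2}^4 .
\]
Applying Cauchy--Schwarz in $(\eta,a)$ to \eqref{collision}, we obtain
\[
\Big| \int \phi\, \cC \, d\eta \Big|
\le \frac{1}{2\pi} \int k_\phi(b) \|G_b\|_{L^2}^2 \, db,
\qquad
k_\phi(b)^2 := \frac12 \int_{|a| \le |b|} \|\Delta_a \Delta_b \phi\|_{L^2}^2 \, da.
\]
Let $|a| \le |b|$. If $\phi = |\eta|$, then $\Delta_a \Delta_b \phi$ is a
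translate of $\pm 2\, \mathbf 1_{[0,|a|]} * \mathbf 1_{[0,|b|]}$. Its squared
$L^2$ norm is $4(a^2|b| - |a|^3/3)$, and hence $k_\phi(b) = b^2$. If
$\phi = \sgn(\eta - \eta_0)$, then $|\Delta_a \Delta_b \phi|$ equals $2$ on two
intervals of length $|a|$ and vanishes elsewhere. Hence $k_\phi(b) = 2|b|$.
We conclude with \eqref{dp}.
\end{proof}

\subsection{The interaction functional}

By \eqref{kinetic} and Corollary \ref{C:collision},
\begin{equation}
\partial_t m + \partial_x j = 0, \qquad \partial_t j + \partial_x e = 0.
\label{conservation}
\end{equation}
By approximation, these laws hold in the sense of distributions for $H^1$
solutions. For a Lipschitz function $w : \R \to \R$ define
\[
I_w(t) := \iint w'(x - x') \big( j(x) m(x') - m(x) j(x') \big) \, dx\, dx'.
\]
We write simply $I$ when $w(r) = |r|$.

\begin{lem}\label{L:virial}
Let $u$ be an $H^1$ solution and let $s \le t$. Then
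\begin{gather}
|I(t)| \le M P(t), \label{Ibound} \\
4\pi\, |P(t) - P(s)| \le I(t) - I(s). \label{PI}
\end{gather}
In particular, $I$ is nondecreasing. If $w$ and $w'$ are both Lipschitz, then
\begin{equation}
|I_w(t) - I_w(s)| \le M \|w''\|_{L^\infty} \int_s^t E \, dt'.
\label{Iw}
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{Ibound} holds because $\int |j| \, dx \le P$ and $2\mu = M$.
All quantities in the statement are continuous on $H^1$, so by
Theorem \ref{T:local} we may assume that $u$ is an $H^\infty$ solution.
From \eqref{conservation},
\[
\frac{d}{dt} I_w = \iint w''(x - x')
\big( e(x) m(x') + m(x) e(x') - 2 j(x) j(x') \big) \, dx\, dx'.
\]
The last factor equals $\iint (\eta - \eta')^2 f(x,\eta) f(x',\eta')\,d\eta\,d\eta'$.
It is nonnegative, and its integral in $(x,x')$ is at most $2\mu E$. This proves
\eqref{Iw}. For $w = |r|$ we have $w'' = 2\delta_0$, and therefore
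\begin{equation}
\frac{d}{dt} I = 2 \int d_2 \, dx.
\label{Bony}
\end{equation}
On the other hand, \eqref{kinetic} and \eqref{abs} give
$|\frac{d}{dt} P| \le \frac{1}{2\pi} \int d_2 \, dx$. Together these prove
\eqref{PI}.
\end{proof}

\subsection{Mass coordinates}

For $\alpha \in (0,\mu)$ let
\[
X(t,\alpha) := \inf \Big\{ x : \int_{-\infty}^x m(t,x') \, dx' \ge \alpha \Big\}.
\]
The map $X(t,\cdot)$ pushes Lebesgue measure on $(0,\mu)$ forward to
$m(t,x)\,dx$. On $\Omega := (0,\mu)^2$ define the separation
\[
Z(t,\alpha,\alpha') := X(t,\alpha) - X(t,\alpha').
\]
The first estimate below is a one-dimensional case of the Benamou--Brenier
inequality \cite{BB}.

\begin{lem}\label{L:transport}
Let $u$ be an $H^1$ solution and let $s \le t$. Then
\begin{equation}
\|Z(t) - Z(s)\|_{L^2(\Omega)} \le 2 \sqrt{\mu} \int_s^t \sqrt{E} \, dt',
\label{Zspeed}
\end{equation}
and for every Lipschitz $w$,
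\begin{equation}
\int_\Omega \big( w(Z(t)) - w(Z(s)) \big) \, d\alpha\, d\alpha'
= \int_s^t I_w \, dt'.
\label{Zvirial}
\end{equation}
\end{lem}

\begin{proof}
Convolve $m$, $j$, and $e$ in $x$ with a Gaussian approximation to the identity.
This preserves the first law in \eqref{conservation} and the inequality
$j^2 \le me$, and it makes $m$ positive and $C^1$. For the regularized densities,
the implicit function theorem gives $\partial_t X = (j/m)(t,X)$. Hence
\[
\|\partial_t X\|_{L^2(0,\mu)}^2 = \int \frac{j^2}{m} \, dx \le E.
\]
As the regularization is removed, the functions $X(t,\cdot)$ converge almost
everywhere. Fatou's lemma then yields
$\|X(t) - X(s)\|_{L^2} \le \int_s^t \sqrt{E}\,dt'$, which implies \eqref{Zspeed}.

Suppose that $w$ is smooth and that $w$ and $w'$ are bounded. Then
\[
\int_\Omega w(Z) \,d\alpha\,d\alpha' = \iint w(x - x') m(x) m(x') \, dx\, dx',
\]
and \eqref{Zvirial} follows from \eqref{conservation}. A general $w$ is a
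pointwise limit of such functions $w_n$, with $w_n' \to w'$ boundedly and almost
everywhere. We pass to the limit by dominated convergence. On the left side the
dominating function is a multiple of $|Z(t) - Z(s)|$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Besides the results of \S\ref{S:kinetic}, we need one further estimate. Its
proof is postponed to \S\ref{S:bilinear}.

\begin{prop}\label{P:H1}
Every $H^1$ solution on an interval $[0,\tau]$ satisfies
\begin{equation}
\sup_{[0,\tau]} E \lesssim E(0) + \mu^2 (1 + \mu) \sup_{[0,\tau]} P^2.
\label{H1}
\end{equation}
\end{prop}

\subsection{Growth forces expansion}

We first treat a single null direction.

\begin{prop}\label{P:expansion}
Let $u$ be an $H^1$ solution on $[0,T)$ for which $E$ is unbounded. Then
$M \ge 4\pi$, and there is a time $t_1 < T$ such that
\begin{equation}
L(t) := \int_{t_1}^t I \, dt' \to \infty \quad \text{as } t \to T.
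\label{length}
\end{equation}
Moreover, for all $t \in (t_1,T)$ and $x_0 \in \R$,
\begin{equation}
\int_{|x - x_0| \ge L(t)/(4\mu^2)} m(t,x) \, dx \gtrsim \mu^{-5}.
\label{escape1}
\end{equation}
\end{prop}

\begin{proof}
\textbf{Comparison of $E$ with $I$.}
By Proposition \ref{P:H1}, $P$ is unbounded. Estimates \eqref{Ibound} and
\eqref{PI} give
\begin{equation}
(4\pi - M) P(t) \le (4\pi + M) P(0),
\label{threshold}
\end{equation}
and so $M \ge 4\pi$. Since $I$ is nondecreasing, \eqref{PI} also gives
\[
\sup_{[0,t]} P \le P(0) + \frac{I(t) - I(0)}{4\pi}.
\]
Thus $I(t) \to +\infty$ as $t \to T$. Inserting this bound into \eqref{H1}, we
find a time $t_1 < T$ and a number $A$ with $A^2 \lesssim \mu^3$ such that
\begin{equation}
I(t) > 0 \quad \text{and} \quad \sqrt{E(t)} \le A\, I(t)
\qquad \text{for } t_1 \le t < T.
\label{EI}
\end{equation}
By \eqref{Zspeed},
\begin{equation}
\|Z(t) - Z(s)\|_{L^2(\Omega)} \le 2\sqrt{\mu}\, A \int_s^t I \, dt',
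\qquad t_1 \le s \le t < T.
\label{ZI}
\end{equation}
Set $\kappa := (16 \mu A^2)^{-1}$, so that $\kappa \gtrsim \mu^{-4}$.

\textbf{The motion has infinite length.}
Suppose that \eqref{length} fails. Then $\Lambda(t) := \int_t^T I \, dt'$ is
finite and positive on $[t_1,T)$, and it tends to zero as $t \to T$.
By \eqref{ZI}, there is an almost everywhere finite function $Z(T)$ on $\Omega$
such that
\begin{equation}
\|Z(T) - Z(t)\|_{L^2(\Omega)} \le 2\sqrt{\mu}\, A\, \Lambda(t).
\label{ZT}
\end{equation}

Fix $\ell > 0$ and let
\[
w(r) := \int_0^{|r|} (1 - r'/\ell)_+ \, dr'.
\]
The function $|r| - w(r)$ has a Lipschitz derivative, with Lipschitz constant
$1/\ell$. We apply \eqref{Iw} to it and use \eqref{EI} and the monotonicity of
$I$. For $t_1 \le s \le t < T$ this gives
\[
|I(t) - I_w(t)| \le |I(s) - I_w(s)| + \frac{M A^2}{\ell} \, I(t)\, \Lambda(s).
\]
Divide by $I(t)$, let $t \to T$, and then let $s \to T$. It follows that
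$I_w(t)/I(t) \to 1$. Hence, by \eqref{Zvirial} and \eqref{ZT},
\begin{equation}
\frac12 \Lambda(t) \le \int_t^T I_w \, dt'
= \int_\Omega \big( w(Z(T)) - w(Z(t)) \big) \, d\alpha\, d\alpha'
\label{gain}
\end{equation}
for all $t$ close to $T$.

The function $w$ takes its minimum at $r = 0$ and its maximum on $|r| \ge \ell$.
The last integrand can therefore be positive only on the set
\[
\Omega_t := \{ Z(T) \ne 0, \ |Z(t)| < \ell \}.
\]
On this set it is at most $|Z(T) - Z(t)|$. Combining \eqref{gain},
Cauchy--Schwarz, and \eqref{ZT}, we get
\[
\frac12 \Lambda(t) \le |\Omega_t|^{1/2} \cdot 2\sqrt{\mu}\, A\, \Lambda(t),
\]
that is, $|\Omega_t| \ge \kappa$. Since $Z(t) \to Z(T)$ in measure,
\[
\big| \{ 0 < |Z(T)| < 2\ell \} \big| \ge \kappa.
\]
The constant $\kappa$ does not depend on $\ell$, whereas these sets have finite
measure and decrease to the empty set as $\ell \to 0$. This contradiction proves
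\eqref{length}.

\textbf{Escape of mass.}
Fix $t \in (t_1,T)$. Identity \eqref{Zvirial} with $w = |r|$ reads
\[
L(t) = \int_\Omega \big( |Z(t)| - |Z(t_1)| \big) \, d\alpha\, d\alpha'.
\]
Let $\Omega' := \{ |Z(t)| \ge L(t)/(2\mu^2) \}$. Since $|\Omega| = \mu^2$, the
complement of $\Omega'$ contributes at most $L(t)/2$. By \eqref{ZI}, the set
$\Omega'$ contributes at most $2\sqrt{\mu}\, A\, L(t) |\Omega'|^{1/2}$.
Therefore $|\Omega'| \ge \kappa$.

If $(\alpha,\alpha') \in \Omega'$, then at least one of $X(t,\alpha)$ and
$X(t,\alpha')$ lies at distance at least $L(t)/(4\mu^2)$ from $x_0$. The left
side of \eqref{escape1} is thus at least $\kappa/(2\mu) \gtrsim \mu^{-5}$.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{T:main}]
In case (a), Theorem \ref{T:local} shows that one of $\|\partial_x u\|_{L^2}$
and $\|\partial_y u\|_{L^2}$ is unbounded. By the symmetry of \eqref{null}, we
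may assume that it is the second. Proposition \ref{P:expansion} then gives
$M \ge 4\pi$. Since $|x - x_0| \le |z - z_0|$ when $x_0$ is the $x$-coordinate of
$z_0$, it also gives \eqref{escape} with $R(t) = L(t)/(4\mu^2)$. Finally,
\eqref{rate} follows from \eqref{length}, because
$I \le MP \lesssim M\|u\|_{\dot H^{1/2}}^2$.

In case (b) we use the pseudoconformal transformation
\[
v(s,x,y) := \frac1s \, e^{ixy/s} \, u\Big( -\frac1s, \frac xs, \frac ys \Big),
\qquad -1 \le s < 0.
\]
A direct computation shows that $v$ solves \eqref{null} and has the same mass as
$u$. Since $u \in C([1,\infty); \Sigma)$, we have $v \in C([-1,0); H^1)$.
Furthermore,
\[
\|v\|_{L^4([-1,0) \times \R^2)} = \|u\|_{L^4([1,\infty) \times \R^2)},
\]
and the right side is infinite because $u$ does not scatter. So $v$ cannot be
continued past $s = 0$, and case (a) applies to it. It yields $M \ge 4\pi$ and
radii $R_v(s)$ tending to infinity as $s \to 0$. With $t = -1/s$ we have
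$|v(s,z)| = t\,|u(t,-tz)|$. Hence \eqref{escape} holds for $u$ with
$R(t) = t\, R_v(-1/t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}, parts \textup{(i)} and \textup{(ii)}]
If $M < 4\pi$, then $P$ is bounded by \eqref{threshold}, which used only
Lemma \ref{L:virial}. Under the hypothesis of (ii), $P$ is bounded by assumption.
In either case Proposition \ref{P:H1} bounds $\|\partial_y u\|_{L^2}$. Exchanging
$x$ and $y$ bounds $\|\partial_x u\|_{L^2}$ as well. Thus $u$ is global and
bounded in $H^1$.

If $u_0 \in \Sigma$, then local conservation of mass gives
\[
\| |z| u(t) \|_{L^2} \le \| |z| u_0 \|_{L^2} + 2 \int_0^t \|\nabla u\|_{L^2} \, dt'
= O(1 + t).
\]
By Chebyshev's inequality this is incompatible with \eqref{escape}. Therefore
$u$ scatters.
\end{proof}

\section{Bilinear estimates}\label{S:bilinear}

It remains to prove Proposition \ref{P:H1} and part (iii) of
Theorem \ref{T:global}. By Theorem \ref{T:local}, it is enough to prove the
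estimates for $H^\infty$ solutions on a compact interval $[0,\tau]$.

\subsection{An estimate with source terms}

The following lemma is the identity of \cite{Bo, PV} with the source terms
retained. Frequency-localized estimates of this type have been used for other
nonlinear Schr\"odinger problems in \cite{Sm, IT, SZ}.

For a real function $\phi(\eta)$ of polynomial growth, set
\[
[\phi] := \sup_{[0,\tau]} \iint |\phi| f \, d\eta\, dx
+ \int_0^\tau \!\! \int \Big| \int \phi\, \cC \, d\eta \Big| \, dx\, dt.
\]

\begin{lem}\label{L:bilinear}
For any two such functions $\phi$ and $\chi$,
\[
\int_0^\tau \!\! \int \iint \phi(\eta) \chi(\eta') (\eta - \eta')
f(t,x,\eta) f(t,x,\eta') \, d\eta\, d\eta'\, dx\, dt \le 2 [\phi] [\chi].
\]
\end{lem}

\begin{proof}
Let $m_\phi$, $j_\phi$, and $c_\phi$ be the integrals in $\eta$ of $\phi f$,
$\eta \phi f$, and $\phi\, \cC$, respectively. By \eqref{kinetic},
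$\partial_t m_\phi + \partial_x j_\phi = c_\phi$, and likewise for $\chi$. Hence
\begin{align*}
\frac{d}{dt} \iint_{x > x'} m_\phi(x) m_\chi(x') \, dx\, dx'
={}& \int ( j_\phi m_\chi - m_\phi j_\chi ) \, dx \\
&+ \iint_{x > x'} \big( c_\phi(x) m_\chi(x') + m_\phi(x) c_\chi(x') \big)
\, dx\, dx'.
\end{align*}
The time integral of the first term on the right is the quantity to be
estimated. The boundary terms and the source terms together are at most
$2[\phi][\chi]$.
\end{proof}

\subsection{Control of a full derivative}

The point of the next proof is that the mass at frequencies much larger than
$\sup P$ is small, however large the total mass may be.

\begin{proof}[Proof of Proposition \ref{P:H1}]
Set $P_* := \sup_{[0,\tau]} P$. By \eqref{Bony} and \eqref{Ibound},
\begin{equation}
\cD := \int_0^\tau \!\! \int d_2 \, dx\, dt \le 2\mu P_*.
\label{D}
\end{equation}
Introduce the finite quantity
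\[
\cS := \int_0^\tau \!\! \int \iiint_{|a| \le |b|}
b^2 \, |G_b(\eta)| \, |G_b(\eta + a)| \, d\eta\, da\, db\, dx\, dt.
\]
If $\phi'$ is Lipschitz, then
$|\Delta_a \Delta_b \phi| \le |a| |b| \|\phi''\|_{L^\infty}$. So
Lemma \ref{L:collision} gives
\[
\int_0^\tau \!\! \int \Big| \int \phi\, \cC \, d\eta \Big| \, dx\, dt
\lesssim \|\phi''\|_{L^\infty} \, \cS.
\]
Taking $\phi = \eta^2$, we get
\begin{equation}
\sup_{[0,\tau]} E \lesssim E(0) + \cS.
\label{ES}
\end{equation}
Consequently
\begin{equation}
[\phi] \lesssim E(0) + \cS
\qquad \text{whenever } |\phi| \le \eta^2 \text{ and } |\phi''| \lesssim 1.
\label{quadratic}
\end{equation}

Let $N > 0$ be a frequency to be chosen. Take $\chi(\eta) = \chi_0(\eta/N)$,
where $\chi_0 : \R \to [0,1]$ is a fixed smooth function that vanishes on
$[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. By Chebyshev's inequality,
\eqref{Lip}, and \eqref{D},
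\begin{equation}
[1] = \mu, \qquad
[\chi] \lesssim \frac{P_* + \cD}{N} \lesssim \frac{(1 + \mu) P_*}{N}.
\label{chi}
\end{equation}
Split $G_b = G_b^{\mathrm{hi}} + G_b^{\mathrm{lo}}$, where $G_b^{\mathrm{hi}}$ is
the restriction of $G_b$ to the set on which both $|\eta| \ge N$ and
$|\eta + b| \ge N$. Define
\[
\cB := \int_0^\tau \!\! \iint |b|^3 \|G_b\|_{L^2}^2 \, db\, dx\, dt,
\qquad
\cB^{\mathrm{hi}} := \int_0^\tau \!\! \iint |b|^3
\|G_b^{\mathrm{hi}}\|_{L^2}^2 \, db\, dx\, dt.
\]

The function $\psi(\eta) := \eta |\eta|$ satisfies
\[
(\psi(\eta) - \psi(\eta'))(\eta - \eta') \ge \tfrac12 |\eta - \eta'|^3.
\]
Both $\psi$ and $\chi\psi$ obey the hypotheses of \eqref{quadratic}, uniformly in
$N$. Apply Lemma \ref{L:bilinear} to the pairs $(\psi, 1)$ and
$(\chi\psi, \chi)$, and symmetrize in $\eta$ and $\eta'$. The symmetrized
integrands are nonnegative. Using \eqref{quadratic} and \eqref{chi}, we obtain
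\begin{equation}
\cB \lesssim \mu \, (E(0) + \cS),
\qquad
\cB^{\mathrm{hi}} \lesssim \frac{(1 + \mu) P_*}{N} \, (E(0) + \cS).
\label{B}
\end{equation}

We now estimate $\cS$. For each $b$, the function $G_b^{\mathrm{lo}}$ vanishes
outside a set of measure at most $4N$. Hence
\begin{align*}
\iint_{|a| \le |b|} |G_b(\eta)| \, |G_b(\eta + a)| \, d\eta\, da
&\le \|G_b^{\mathrm{lo}}\|_{L^1}^2
+ 4|b| \, \|G_b^{\mathrm{hi}}\|_{L^2} \|G_b\|_{L^2} \\
&\le 4N \|G_b\|_{L^2}^2
+ 4|b| \, \|G_b^{\mathrm{hi}}\|_{L^2} \|G_b\|_{L^2}.
\end{align*}
Multiply by $b^2$ and integrate in $b$, $x$, and $t$. By Cauchy--Schwarz,
\eqref{D}, and \eqref{B},
\[
\cS \le 4N \cD + 4 \big( \cB \, \cB^{\mathrm{hi}} \big)^{1/2}
\le 8 N \mu P_* + C \Big( \frac{\mu (1 + \mu) P_*}{N} \Big)^{1/2} (E(0) + \cS).
\]
With the choice $N = 4C^2 \mu (1 + \mu) P_*$, the last term equals
$\frac12(E(0) + \cS)$. Therefore
\[
\cS \lesssim E(0) + \mu^2 (1 + \mu) P_*^2,
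\]
and \eqref{H1} follows from \eqref{ES}.
\end{proof}

\subsection{A scale-invariant estimate}

For data that are only in $L^2$, we replace $I$ by a bounded functional, modeled
on Glimm's interaction potential \cite{Gl}.

\begin{proof}[Proof of Theorem \ref{T:global}, part \textup{(iii)}]
Here $\mu < \pi$. Define
\[
J(t) := \int_{\R^4} \sgn(x - x') \sgn(\eta - \eta')
f(t,x,\eta) f(t,x',\eta') \, dx\, d\eta\, dx'\, d\eta',
\]
so that $|J| \le \mu^2$. By \eqref{kinetic},
\begin{align*}
\frac{d}{dt} J ={}& 2 \int d_1 \, dx \\
&+ 2 \iiint \sgn(x - x') f(x',\eta')
\Big( \int \sgn(\eta - \eta') \, \cC(x,\eta) \, d\eta \Big) dx\, dx'\, d\eta'.
\end{align*}
By \eqref{sgn}, the second term is at most $\frac{2\mu}{\pi} \int d_1 \, dx$ in
absolute value. Integrating in time gives
\[
\int_0^\tau \!\! \int d_1 \, dx\, dt \le \frac{\pi \mu^2}{\pi - \mu}.
\]
The substitution used in Lemma \ref{L:collision}, followed by Cauchy--Schwarz in
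$\eta$, shows that
\[
\int |u|^4 \, dy
= \frac1\pi \iiint_{|a| \le |b|} G_b(\eta) \overline{G_b(\eta + a)}
\, d\eta\, da\, db
\le \frac2\pi \, d_1.
\]
Since $dz = 2\,dx\,dy$ and $M = 2\mu$, we conclude that
\[
\int_0^\tau \!\! \int_{\R^2} |u|^4 \, dz\, dt
\le \frac{4\mu^2}{\pi - \mu} = \frac{2M^2}{2\pi - M}.
\]
By approximation this holds for $L^2$ solutions, on every compact subinterval of
the interval of existence. Theorem \ref{T:local} now gives global existence and
scattering.
\end{proof}

\end{document}
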